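\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cE{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Uniqueness for SQG and IPM fronts via monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Osgood-type uniqueness criteria for the surface quasi-geostrophic (SQG) and incompressible porous media (IPM) equations force the solution to be almost Lipschitz. We show that sign conditions can take their place, and obtain well-posedness for discontinuous solutions. For SQG, a patch with $C^2$ boundary is the only weak solution with values in $[0,1]$ that has its initial datum. It is also stable in this class, which yields the inviscid limit and the sharp front limit, with optimal rates, on the whole lifespan of the patch. For IPM, we prove uniqueness under a one-sided Osgood condition on the pressure. We construct local solutions satisfying this condition for every bounded decreasing density profile over regular level curves. As a consequence, we derive the stable Muskat problem as a limit of smooth IPM flows.
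\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Uniqueness of SQG flows}\label{S11}

The SQG equation on $\R^2$, with optional dissipation, is
\begin{equation}\label{sqg}
\left\{
\begin{array}{l}
\partial_t\theta+\dv(\theta u)+\nu(-\Delta)^{\gamma/2}\theta=0,\\[1mm]
u=\nabla^\perp(-\Delta)^{-1/2}\theta=K*\theta,\qquad K(x)=-\dfrac{x^\perp}{2\pi|x|^3}.
\end{array}
\right.
\end{equation}
Here $x^\perp=(-x_2,x_1)$, $\nu\geq0$ and $\gamma\in(0,2]$. The case of main interest is $\nu=0$. By a weak solution we mean a distributional solution $\theta\in L^\infty([0,T];L^1\cap L^\infty)$ that is weakly continuous in time with values in $L^2$.

The uniqueness theory for \eqref{sqg} descends from the one for the $2$D Euler equations, due to Yudovich \cite{Y63,Y95} and Vishik \cite{V99}. Azzam and Bedrossian \cite{AB} proved uniqueness when $\nabla\theta\in\mathrm{BMO}$. Dom\'inguez and Milman \cite[Theorem 1.3]{DM} extended this, for both SQG and IPM, to solutions with
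\begin{equation}\label{vishik}
\sup_{t}\,\sup_{N\geq0}\frac1{\Pi(N)}\sum_{j=0}^N2^j\|\Delta_j\theta(t)\|_{L^\infty}<\infty,
\qquad\int_1^\infty\frac{dr}{\Pi(r)}=\infty,
\end{equation}
where $\Delta_j$ are the Littlewood--Paley blocks and $\Pi$ is a regular growth function. See also \cite{IKKL}. A question that drives \cite{DM} is how far uniqueness classes can be enlarged.

For the Euler equations, conditions on size alone cannot go much further. Choi \cite{Choi}, Coiculescu \cite{Coi} and Hou, Qin, Song and Zhang \cite{HQSZ} have recently shown that uniqueness fails, without forcing, for vorticities in every $L^p$ with $p<\infty$. For SQG and IPM the situation is less satisfactory than for Euler. Yudovich's theorem covers vortex patches, whereas \eqref{vishik} implies $\theta\in C^\alpha$ for all $\alpha<1$. It therefore excludes temperature fronts and fluid interfaces, which are among the main reasons for studying these equations.

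Fronts are treated instead by contour dynamics, where one assumes that the solution keeps its initial form.

\begin{definition}[SQG patches]\label{DefPatch}
A \emph{$C^2$ patch} on $[0,T]$ is a family of bounded open sets $D(t)\subset\R^2$ with the following properties. The boundary $\Gamma(t)$ consists of finitely many disjoint simple closed curves $z(t,\cdot)$, each separating $D(t)$ from its exterior. The functions $z,z_t,z_\alpha,z_{\alpha\alpha}$ are continuous in $(t,\alpha)$, and $z_\alpha\neq0$. With $n$ the inner unit normal,
\begin{equation}\label{contour}
z_t\cdot n(z)=\frac1{2\pi}\int_{\Gamma(t)}\frac{n(y)^\perp\cdot n(z)}{|z-y|}\,d\sigma(y).
\end{equation}
\end{definition}

For such a family, $1_{D(t)}$ is a weak solution of \eqref{sqg} with $\nu=0$. Local existence was proved by Rodrigo \cite{Rod} for smooth periodic fronts, and by Gancedo \cite{Gan} for closed curves in $H^3$. Non-circular global examples were found in \cite{CCGS}. C\'ordoba, C\'ordoba and Gancedo \cite{CCG} proved that the solution is unique \emph{among regular patches}.

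On the other hand, every integrable datum with $0\leq\theta_0\leq1$ has a global weak solution with $0\leq\theta\leq1$. It is obtained by vanishing viscosity, using Resnick's compactness argument \cite{Res} and the maximum principle \cite{CC}. As far as we know, it has been open whether this solution must be the patch when $\theta_0=1_{D(0)}$. The difficulty is that the velocity of a patch is not even bounded. Our first theorem answers the question.\footnote{We write $A\lesssim B$ if $A\leq CB$ for a constant $C$ whose dependence is specified in the text, and $A\approx B$ if $A\lesssim B\lesssim A$.}

\begin{theorem}\label{ThmSQG}
Let $D(t)$ be a $C^2$ patch on $[0,T]$. Let $\theta$ be any weak solution of \eqref{sqg}, with $\nu\geq0$, such that $0\leq\theta\leq1$. Set
\[
\mathcal D(t):=\int_{\R^2}\min\{1,\dist(x,\Gamma(t))\}\,|\theta(t,x)-1_{D(t)}(x)|\,dx.
\]
Then, for $t\in[0,T]$,
\begin{equation}\label{mainSQG}
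\|\theta(t)-1_{D(t)}\|_{L^1}^2\lesssim\mathcal D(t)\lesssim\mathcal D(0)+\nu t,
\end{equation}
with constants depending only on the patch, $T$, $\gamma$ and an upper bound for $\|\theta(0)\|_{L^1}$. In particular:
\begin{enumerate}
\item[(i)] If $\nu=0$ and $\theta(0)=1_{D(0)}$, then $\theta(t)=1_{D(t)}$ for all $t\in[0,T]$.
\item[(ii)] If $\theta(0)=1_{D(0)}$, then $\|\theta(t)-1_{D(t)}\|_{L^1}\lesssim\sqrt{\nu t}$.
\item[(iii)] If $\nu=0$, and $\theta(0)=1_{D(0)}$ outside the $\delta$-neighborhood of $\Gamma(0)$, where $\delta\leq1$, then $\|\theta(t)-1_{D(t)}\|_{L^1}\lesssim\delta$.
\end{enumerate}
\end{theorem}

No regularity, renormalization property or energy inequality is assumed for $\theta$. Both rates are optimal. For (ii) with $\gamma=2$, take $D$ to be a disc and $\theta=e^{\nu t\Delta}1_D$. For (iii), look at $t=0$.

Part (iii) concerns the \emph{almost sharp fronts} of C\'ordoba, Fefferman and Rodrigo \cite{CFR}. They derived \eqref{contour} in the limit $\delta\to0$ for solutions that are assumed to keep a thin transition layer. Fefferman and Rodrigo \cite{FR} constructed such solutions for analytic data. Theorem \ref{ThmSQG} justifies the limit with no assumption on the later structure of the layer, for as long as the patch is regular.

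\subsection{A one-sided Osgood condition for IPM}

We consider IPM in the channel $\Omega=\T\times(0,1)$, $\T=\R/\Z$, with coordinates $(x,y)$:
\begin{equation}\label{ipm}
\left\{
\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0,\\[1mm]
u+\nabla p=-\rho e_2,\qquad\dv u=0,\qquad u_2|_{\partial\Omega}=0.
\end{array}
\right.
\end{equation}
The pressure is periodic in $x$. Weak solutions are bounded and weakly continuous in time, and test functions need not vanish on $\partial\Omega$.

When $\rho$ takes two values, \eqref{ipm} is the Muskat problem. It is locally well posed, within contour dynamics, when the heavier fluid lies below a graph, and ill posed when it lies above \cite{CG,CGO}. Here bounds on the range of $\rho$ are not a good selection principle. In the plane, convex integration produces infinitely many weak solutions that respect these bounds, for unstable interfaces \cite{Sz,CCF} and also for non-horizontal stable ones \cite{FS}. We use instead a condition on the pressure.

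\begin{definition}[Stable solutions]\label{DefStable}
Let $\mu:[0,\infty)\to[0,\infty)$ be concave and increasing, with $\mu(0)=0$ and
\begin{equation}\label{osgood}
\int_0^1\frac{dr}{\mu(r)}=\infty.
\end{equation}
A weak solution of \eqref{ipm} on $[0,T]$ is \emph{$\mu$-stable} if the following two conditions hold.
\begin{enumerate}
\item[(i)] It is Lagrangian. That is, there are maps $X(t,\cdot):\Omega\to\R\times[0,1]$, measure preserving modulo $\Z e_1$, such that for a.e.\ $(t,a)$
\[
X(t,a)=a+\int_0^tu(t',X(t',a))\,dt',\qquad\rho(t,X(t,a))=\rho(0,a).
\]
\item[(ii)] For a.e.\ $(t,z)$ and all $z'\in\R\times[0,1]$,
\begin{equation}\label{onesided}
p(t,z')\geq p(t,z)+\nabla p(t,z)\cdot(z'-z)-\mu(|z'-z|^2).
\end{equation}
\end{enumerate}
We call the solution \emph{stable} if it is $\mu$-stable for some $\mu$.
\end{definition}

Suppose that $u$ and $\nabla p$ have a concave Osgood modulus of continuity $m$, which is what \eqref{vishik} provides. Then the solution is stable, with $\mu(r)=\sqrt r\,m(\sqrt r)$. But \eqref{onesided} is a bound from below only. It holds with a linear $\mu$ whenever $D^2p\geq-C$, and this allows $\nabla p$ and $\rho$ to jump.

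\begin{theorem}\label{ThmUniq}
Two $\mu$-stable solutions of \eqref{ipm} with the same initial datum coincide. If $\mu$ is linear, the flows of any two $\mu$-stable solutions satisfy
\[
\|X_1(t)-X_2(t)\|_{L^2}\leq C(\mu,T)\,\|\rho_1(0)-\rho_2(0)\|_{L^2}.
\]
\end{theorem}

The proof is short. The substantial point is that stable solutions exist for a large class of rough data, to which we turn next.

\subsection{Densities with an arbitrary decreasing profile}

We describe a density by its \emph{profile} $F(s)$ and its \emph{level curves} $y=h(x,s)$, so that
\begin{equation}\label{level}
\rho(x,h(x,s))=F(s),\qquad h(x,0)=0,\quad h(x,1)=1,\quad J:=\partial_sh>0.
\end{equation}
For functions of $(x,s)\in Q:=\T\times(0,1)$, we write $\nabla=(\partial_x,\partial_s)$ and use the norms
\[
\|w\|_k:=\|w\|_{L^2_sH^k_x},\qquad|w|_k:=\|w\|_{L^\infty_sH^k_x},
\]
which count only derivatives along the level curves. Put
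\[
\cL(h):=\|1/J\|_{L^\infty}+|\nabla h|_3,\qquad\cN(h):=\cL(h)+\|\nabla h\|_5.
\]

\begin{theorem}\label{ThmExist}
Let $F\in L^\infty(0,1)$ satisfy $F'\leq L$ in the sense of distributions, for some $L\geq0$. Let $\rho_0$ be given by \eqref{level}, with level curves $h_0$ such that $\cN(h_0)<\infty$. There are $T>0$ and $C$, depending only on upper bounds for $\|F\|_{L^\infty}$, $L$ and $\cN(h_0)$, such that \eqref{ipm} has exactly one stable solution on $[0,T]$ with datum $\rho_0$. This solution has the form \eqref{level}, with the same $F$, and
\[
\cN(h(t))\leq C,\qquad D^2p(t)\geq-C,\qquad\|u(t)\|_{L^\infty}+\|u(t)\|_{BV}\leq C.
\]
\end{theorem}

\begin{example}
Every bounded nonincreasing $F$ is allowed. Examples are the power laws $-\operatorname{sgn}(s-\frac12)|s-\frac12|^\alpha$ with $\alpha\in(0,1)$, a decreasing Cantor staircase, and profiles with a dense set of jumps. Any Lipschitz function may be added to these.
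\end{example}

\begin{example}
A decreasing step function gives the multi-phase Muskat problem. The time $T$ does not depend on the number of interfaces, nor on the spacing of the values of $s$ at which $F$ jumps. For two nearby interfaces, a uniform lifespan was obtained by Castro and Zou \cite{CZ} in analytic spaces.
\end{example}

A one-sided restriction on $F$ cannot be avoided, since an upward jump gives the ill-posed Muskat problem.

\subsection{The Muskat problem as a limit of smooth flows}

The classical theory gives a lifespan of order $\delta$ for a smooth density with a transition layer of width $\delta$. Theorem \ref{ThmExist} gives a lifespan independent of $\delta$. In fact, such solutions exist for as long as the limiting interface is a smooth graph.

\begin{theorem}\label{ThmMuskat}
Let $\rho_->\rho_+$. Let $\eta$ belong to $C([0,T];H^k(\T))$ for every $k$, with $0<\eta<1$, and assume that
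\[
\rho=\rho_-1_{\{y<\eta(t,x)\}}+\rho_+1_{\{y>\eta(t,x)\}}
\]
is a weak solution of \eqref{ipm}. Let $f\in C^\infty(\R)$ be nonincreasing, with $f(r)=\rho_\pm$ for $\pm r\geq1$.

Then, for all small $\delta>0$, the smooth solution $\rho^\delta$ with datum $f\big((y-\eta(0,x))/\delta\big)$ exists on $[0,T]$. Moreover, there are functions $\eta^\delta$, converging to $\eta$ in $C([0,T];H^k(\T))$ for every $k$, such that
\[
\rho^\delta=\rho_\pm\quad\text{for}\quad\pm(y-\eta^\delta)\geq C\delta,\qquad\|\nabla\rho^\delta\|_{L^\infty}\leq C/\delta,
\]
with $C$ independent of $\delta$.
\end{theorem}

\begin{remark}
We point out what is not proved. The theorems say nothing after the front loses regularity, and they give no new uniqueness class for the Euler equations. For SQG, we do not know whether the assumption $0\leq\theta\leq1$ can be removed. Nor do we claim that the solutions in Theorem \ref{ThmSQG}(iii) remain smooth.
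\end{remark}

\subsection{Summary of the method}

For both equations the argument has three steps, compared in Table \ref{Tab}.

\medskip
\textbf{Step 1:} Measure perturbations in a distance adapted to the front.

\textbf{Step 2:} Isolate the terms that contain the unbounded gradient, and show that they cancel or have a good sign.

\textbf{Step 3:} Bound what remains using only regularity along the front.
\medskip

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|}\hline
&SQG&IPM\\\hline
Distance&weighted $L^1$ norm&$L^2$ norm of the displacement\\\hline
Sign condition&$0\leq\theta\leq1$&$F'\leq L$, or $D^2p\geq-C$\\\hline
Key estimate&Lemma \ref{LemComm}&Proposition \ref{PropEnergy}\\\hline
\end{tabular}
\medskip
\caption{SQG vs.\ IPM}\label{Tab}
\end{table}

Several ingredients come from earlier work. Weighting a difference of indicator functions by the distance to an interface is a device from the weak--strong uniqueness theory of Fischer and Hensel \cite{FH}. For circular Euler patches it is related to the argument of Sideris and Vega \cite{SV}. The commutator form of the SQG nonlinearity is due to Resnick \cite{Res}. Theorem \ref{ThmUniq} is the usual contraction argument for semiconvex gradient flows, applied to the Lagrangian formulation of IPM studied by Otto \cite{Otto} and Brenier \cite{Bre}. Level set coordinates were used for a relaxed version of IPM in \cite{CFG}. Propagating only tangential regularity goes back to Chemin \cite{Che}, and the sign in Proposition \ref{PropEnergy} plays the role of the Taylor sign condition in \cite{CL}. The two key estimates in Table \ref{Tab} are, to our knowledge, new.

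\subsection{Road map}

Section \ref{SecSQG} treats SQG and Section \ref{SecIPM} treats IPM; they are independent. Appendix \ref{App} states the standard results that we use.

\section{SQG patches}\label{SecSQG}

In this section, implicit constants have the dependence stated in Theorem \ref{ThmSQG}.

\subsection{The distance function}

Let $d(t,x)$ be the signed distance to $\Gamma(t)$, positive in $D(t)$. By compactness there is $r_0\in(0,1)$ with the following properties. Each $x$ with $|d|\leq3r_0$ has a unique nearest point $z\in\Gamma(t)$. In this region $d$ is $C^1$ in $(t,x)$ and $C^2$ in $x$, and
\begin{equation}\label{dist}
x=z+d\,n(z),\qquad\nabla d=n(z),\qquad\partial_td=-z_t\cdot n(z).
\end{equation}
For $y,z\in\Gamma(t)$ we have
\begin{equation}\label{curv}
|n(y)-n(z)|\lesssim|y-z|,\qquad|n(z)\cdot(y-z)|\lesssim|y-z|^2.
\end{equation}
For $x\in\R^2$, $R>0$ and $r\leq r_0$ we have
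\begin{equation}\label{tube}
\sigma\big(\Gamma(t)\cap B(x,R)\big)\lesssim\min\{R,1\},\qquad
\big|\{|d|\leq r\}\cap B(x,R)\big|\lesssim r\min\{R,1\}.
\end{equation}
In view of \eqref{curv}, we may decrease $r_0$ so that, for $x,z$ as in \eqref{dist} and $y\in\Gamma(t)$,
\begin{equation}\label{pyth}
|x-y|^2=|z-y|^2+d^2+O(|d|\,|z-y|^2)\approx|z-y|^2+d^2.
\end{equation}

Fix a smooth, odd, nondecreasing function $\zeta$ such that $\zeta(r)=r$ for $|r|\leq r_0$ and $\zeta'(r)=0$ for $|r|\geq2r_0$. Set
\[
\phi:=\zeta(d).
\]
Then $\phi$ is $C^1$, bounded in $W^{2,\infty}(\R^2)$ uniformly in time, and constant outside a fixed ball. Moreover, $|\phi|\approx\min\{1,|d|\}$.

The velocity $\bar u:=K*1_{D(t)}$ is unbounded near $\Gamma(t)$. Nevertheless, it transports $\phi$ up to a small error.

\begin{lemma}\label{LemTransport}
Off $\Gamma(t)$ we have $|\partial_t\phi+\bar u\cdot\nabla\phi|\lesssim|\phi|$.
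\end{lemma}

\begin{proof}
We may assume that $0<|d|\leq2r_0$. By the divergence theorem,
\[
\bar u(x)=\frac1{2\pi}\int_{\Gamma(t)}\frac{n(y)^\perp}{|x-y|}\,d\sigma(y).
\]
Combining this with \eqref{contour} and \eqref{dist} gives
\[
\partial_td+\bar u\cdot\nabla d=\frac1{2\pi}\int_{\Gamma(t)}n(y)^\perp\cdot n(z)\bigg(\frac1{|x-y|}-\frac1{|z-y|}\bigg)d\sigma(y).
\]
Write $r=|z-y|$. By \eqref{curv}, $|n(y)^\perp\cdot n(z)|\lesssim r$. By \eqref{pyth},
\[
\bigg|\frac1{|x-y|}-\frac1r\bigg|=\frac{\big||x-y|^2-r^2\big|}{r\,|x-y|\,(|x-y|+r)}\lesssim\frac{d^2+|d|r^2}{r(r^2+d^2)}.
\]
Therefore, using \eqref{tube},
\[
|\partial_td+\bar u\cdot\nabla d|\lesssim\int_{\Gamma(t)}\bigg(\frac{d^2}{r^2+d^2}+|d|\bigg)d\sigma\lesssim|d|.
\]
Multiplying by $\zeta'(d)$ completes the proof.
\end{proof}

\subsection{A commutator estimate}

The next lemma bounds a quadratic expression in $f$ by a linear one. The reason this is possible is that a bounded function supported within distance $r$ of $\Gamma(t)$ has mass $O(r)$.

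\begin{lemma}\label{LemComm}
If $|f|\leq1$ and $\|f\|_{L^1}\lesssim1$, then
\[
\bigg|\int_{\R^2}f\,(K*f)\cdot\nabla\phi\,dx\bigg|\lesssim\int_{\R^2}|\phi|\,|f|\,dx.
\]
\end{lemma}

\begin{proof}
Since $K$ is odd, the integral on the left equals
\[
\frac12\iint H(x,y)f(x)f(y)\,dx\,dy,\qquad H(x,y):=K(x-y)\cdot\big(\nabla\phi(x)-\nabla\phi(y)\big).
\]
To justify this, truncate $K$ and pass to the limit, using the $L^2$ convergence of truncated Riesz transforms and the bound
\begin{equation}\label{H1}
|H(x,y)|\lesssim|x-y|^{-1}.
\end{equation}

Near $\Gamma(t)$ there is a better bound. Suppose that $|d(x)|,|d(y)|\leq r_0$. Write $e=x-y$, and let $n_1=\nabla\phi(x)$ and $n_2=\nabla\phi(y)$, which are unit vectors. Expanding in the basis $(n_1,n_1^\perp)$,
\[
e^\perp\cdot(n_1-n_2)=(e^\perp\cdot n_1)\;n_1\cdot(n_1-n_2)+(e\cdot n_1)\;n_1^\perp\cdot(n_1-n_2).
\]
Here $|n_1-n_2|\lesssim|e|$ and $n_1\cdot(n_1-n_2)=\frac12|n_1-n_2|^2$. Also, Taylor's formula for $\phi$ gives $|e\cdot n_1|\lesssim|d(x)-d(y)|+|e|^2$. Hence
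\begin{equation}\label{H2}
|H(x,y)|\lesssim1+\frac{|d(x)-d(y)|}{|x-y|^2}.
\end{equation}

As $H$ is symmetric, it is enough to integrate over $|d(y)|\leq|d(x)|$. Thus the lemma will follow from
\begin{equation}\label{inner}
\int_{\{|d(y)|\leq|d(x)|\}}|H(x,y)|\,|f(y)|\,dy\lesssim|\phi(x)|.
\end{equation}
Let $r=|d(x)|$. If $r>r_0$, then \eqref{H1} bounds the left-hand side by $C(1+\|f\|_{L^1})$, which suffices. If $0<r\leq r_0$, we use \eqref{H2} together with
\[
|d(x)-d(y)|\leq\min\{|x-y|,2r\}.
\]
We split the integral into the ball $B(x,r)$ and the annuli $|x-y|\approx2^jr$. By \eqref{tube}, the left-hand side of \eqref{inner} is bounded by a constant times
\[
|\{|d|\leq r\}|+\int_{B(x,r)}\frac{dy}{|x-y|}+\sum_{j\geq0}\frac{r}{(2^jr)^2}\cdot r\,2^jr\lesssim r.
\]
This proves \eqref{inner}.
\end{proof}

\subsection{Proof of Theorem \ref{ThmSQG}}

We have $\theta u\in L^\infty([0,T];L^1)$. Testing \eqref{sqg} with cutoffs $\chi(x/R)$ and letting $R\to\infty$ shows that $\int\theta\,dx$ is conserved. Since $\phi$ is a constant plus a compactly supported function, a density argument allows us to use $\phi$ as a test function:
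\begin{equation}\label{test1}
\int\phi\,\theta\,dx\,\bigg|_0^t=\int_0^t\!\!\int\theta\,\big(\partial_t\phi+u\cdot\nabla\phi-\nu(-\Delta)^{\gamma/2}\phi\big)\,dx\,dt'.
\end{equation}
Next, $\phi1_{D}=\phi_+$ is Lipschitz and compactly supported, and $u$ is divergence free. So $\int1_Du\cdot\nabla\phi\,dx=\int u\cdot\nabla\phi_+\,dx=0$, and
\begin{equation}\label{test2}
\int\phi\,1_D\,dx\,\bigg|_0^t=\int_0^t\!\!\int1_D\,\big(\partial_t\phi+u\cdot\nabla\phi\big)\,dx\,dt'.
\end{equation}

Let $f:=1_D-\theta$. Because $0\leq\theta\leq1$, we have $|f|\leq1$, and $f$ has the same sign as $\phi$. Therefore
\[
\cE(t):=\int\phi f\,dx=\int|\phi|\,|f|\,dx\approx\mathcal D(t).
\]
Subtract \eqref{test1} from \eqref{test2} and write $u=\bar u-K*f$. This gives
\[
\cE(t)-\cE(0)=\int_0^t\!\!\int\Big(f\,(\partial_t\phi+\bar u\cdot\nabla\phi)-f\,(K*f)\cdot\nabla\phi+\nu\,\theta\,(-\Delta)^{\gamma/2}\phi\Big)dx\,dt'.
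\]
We apply Lemmas \ref{LemTransport} and \ref{LemComm} to the first two terms. For the third we use $\|(-\Delta)^{\gamma/2}\phi\|_{L^\infty}\lesssim1$. We find
\[
\cE(t)\leq\cE(0)+C\int_0^t\cE(t')\,dt'+C\nu t,
\]
and Gronwall's lemma gives the second inequality in \eqref{mainSQG}.

For the first one, \eqref{tube} shows that $\|f\|_{L^1}\lesssim r+\cE/r$ for every $r\leq r_0$. Since $\cE\lesssim1$, we may take $r\approx\sqrt{\cE}$. Finally, $\mathcal D(0)=0$ in cases (i) and (ii), and $\mathcal D(0)\lesssim\delta^2$ in case (iii). \qed

\section{Stable IPM flows}\label{SecIPM}

\subsection{Proof of Theorem \ref{ThmUniq}}

Let $\xi=X_1-X_2$. Since $u_i\in L^\infty([0,T];L^2)$, the function $t\mapsto\|\xi(t)\|_{L^2}^2$ is absolutely continuous. Darcy's law along the flow reads
\[
\partial_tX_i=-\nabla p_i(t,X_i)-\rho_i(0,a)e_2.
\]
By \eqref{onesided}, for a.e.\ $(t,a)$,
\begin{align*}
-\nabla p_1(X_1)\cdot\xi&\leq p_1(X_2)-p_1(X_1)+\mu(|\xi|^2),\\
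\nabla p_2(X_2)\cdot\xi&\leq p_2(X_1)-p_2(X_2)+\mu(|\xi|^2).
\end{align*}
Both flows preserve the measure and the pressures are periodic. Hence the pressure differences have zero integral in $a$. As $|\Omega|=1$, Jensen's inequality gives
\[
\frac12\frac d{dt}\|\xi\|_{L^2}^2\leq2\mu\big(\|\xi\|_{L^2}^2\big)+\|\rho_1(0)-\rho_2(0)\|_{L^2}\|\xi\|_{L^2}.
\]
If the data agree, Osgood's lemma and \eqref{osgood} give $\xi=0$, and hence $\rho_1=\rho_2$. If $\mu$ is linear, Gronwall's lemma gives the stated estimate. \qed

\subsection{The equations in level set coordinates}

Consider a smooth solution of \eqref{ipm} whose datum has the form \eqref{level}, with $F$ and $h_0$ smooth. Let $s(t,x,y)$ be transported by $u$, with $s(0,x,h_0(x,s'))=s'$. Then $\rho=F(s)$. As long as $\partial_ys>0$, the inverse of $s$ in the variable $y$ is a smooth function $h(t,x,s)$ satisfying \eqref{level}.

Write $u=(-\partial_y\psi,\partial_x\psi)$. Since $\int_\Omega u_1=-\int_\Omega\partial_xp=0$, we may take $\psi=0$ on both walls. Put
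\[
\Psi(t,x,s):=\psi(t,x,h),\qquad U(t,x,s):=u(t,x,h).
\]
The chain rule and the transport of $s$ give
\begin{equation}\label{kin}
\nabla\Psi=(U_2-h_xU_1,\,-JU_1),\qquad h_t=\Psi_x,\qquad J_t+(JU_1)_x=0.
\end{equation}
The curl of Darcy's law is $\Delta\psi=-\partial_x\rho$. In the new coordinates it becomes
\begin{equation}\label{ell}
\dv(A\nabla\Psi)=F'h_x=\dv\big(-FJ,\,Fh_x\big),\qquad\Psi|_{s=0,1}=0,
\end{equation}
where
\begin{equation}\label{defA}
A=A(\nabla h):=\begin{pmatrix}J&-h_x\\-h_x&(1+h_x^2)/J\end{pmatrix},\qquad A\nabla\Psi=(JU_2,\,-U_1-h_xU_2).
\end{equation}
Note that $A$ is symmetric and $\det A=1$.

The velocity varies rapidly in $s$ where $F'$ is large. The following combinations do not:
\[
W:=\big(U_2-h_xU_1,\;U_1+h_xU_2+Fh_x,\;h_x\big).
\]
Indeed, \eqref{kin}--\eqref{defA} imply
\begin{equation}\label{Ws}
W_s=\big(-(JU_1)_x,\;(JU_2)_x+FJ_x,\;J_x\big),
\end{equation}
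and $F'$ does not appear. We recover $U$ from $W$ by
\begin{equation}\label{UW}
U=\frac1{1+W_3^2}\big(W_2-FW_3-W_3W_1,\;W_1+W_3(W_2-FW_3)\big).
\end{equation}

\subsection{A priori estimates}

In this subsection, implicit constants depend only on $k$ and on upper bounds for $\|F\|_{L^\infty}$, $L$ and $\cL(h(t))$. They do not depend on any lower bound for $F'$. The inequalities of Appendix \ref{AppCalc} are always applied in the variable $x$, for fixed $s$. Note that $A$ is uniformly elliptic and $|A|_3\lesssim1$. Also $\|\nabla h\|_k\geq1$, because $\int_0^1J\,ds=1$.

The first lemma concerns a fixed time and does not use the evolution equation.

\begin{lemma}\label{LemEll}
\begin{enumerate}
\item[(i)] The functions $\nabla h$, $\nabla\Psi$, $U$ and their first derivatives in $x$ are $O(1)$ in $L^\infty(Q)$.
\item[(ii)] For $k\geq3$,
\[
\|\nabla\Psi\|_k+\|W\|_{k-1}+\|W_s\|_{k-1}+|W|_{k-1}+|U|_{k-1}\lesssim\|\nabla h\|_k.
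\]
\item[(iii)] We have
\begin{equation}\label{Us}
U_s=-\frac{F'h_x}{1+h_x^2}\,(1,h_x)+O(1).
\end{equation}
In the original variables, $|\nabla u|\lesssim1+|F'(s)|$ and $D^2p\geq-C$ with $C\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply $\partial_x^m$ to \eqref{ell}, with the right-hand side in divergence form, and test with $\partial_x^m\Psi$. This yields
\begin{equation}\label{ellm}
\|\partial_x^m\nabla\Psi\|_{L^2}\lesssim\|\nabla h\|_m+\big\|[\partial_x^m,A]\nabla\Psi\big\|_{L^2}.
\end{equation}

(i) For $1\leq m\leq3$, the commutator in \eqref{ellm} is at most $C|A|_3\|\nabla\Psi\|_{m-1}$. By induction, $\|\nabla\Psi\|_3\lesssim1$. Since $H^3(\T)$ is an algebra, \eqref{kin} gives $\|U\|_3+\|JU\|_3\lesssim1$. Then \eqref{Ws} gives $\|W\|_2+\|W_s\|_2\lesssim1$, and the Sobolev inequality in $s$ gives $|W|_2\lesssim1$. By \eqref{UW}, $|U|_2\lesssim1$. The assertion follows from \eqref{kin} and $H^2(\T)\subset W^{1,\infty}(\T)$.

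(ii) By (i) and \eqref{moser1}--\eqref{moser2}, for $1\leq m\leq k$,
\[
\big\|[\partial_x^m,A]\nabla\Psi\big\|_{L^2}\lesssim\|\nabla\Psi\|_{m-1}+\|\nabla h\|_m.
\]
Induction in \eqref{ellm} gives $\|\nabla\Psi\|_k\lesssim\|\nabla h\|_k$. The functions $U$, $JU$ and $W$ are smooth functions of $(\nabla h,\nabla\Psi,F)$, so \eqref{moser1} gives the same bound for them. The remaining estimates follow from \eqref{Ws}, the Sobolev inequality in $s$, and \eqref{UW}.

(iii) Expanding the first two components of \eqref{Ws},
\[
U_{2,s}-h_xU_{1,s}=-JU_{1,x},\qquad U_{1,s}+h_xU_{2,s}=JU_{2,x}-F'h_x.
\]
Solving this system gives \eqref{Us}, and with it the bound for $\nabla u$.

To estimate the pressure, differentiate $(\nabla p)(x,h)=-U-F(s)e_2$ in $x$. This shows that $D^2p$, applied to the tangent vector $(1,h_x)$, equals $-U_x=O(1)$. Moreover, $\Delta p=-\partial_y\rho=-F'/J$. If $n$ is the unit normal to the level curve, it follows that
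\[
D^2p=-\frac{F'}J\,n\otimes n+O(1).
\]
Now use $F'\leq L$.
\end{proof}

According to \eqref{kin}, $\nabla h_t=\partial_x\nabla\Psi$. By Lemma \ref{LemEll}, this loses one derivative with respect to $\nabla h$. The loss is removed by the choice of energy
\[
E_k(t):=\int_QA\,\nabla\partial_x^kh\cdot\nabla\partial_x^kh\,dx\,ds,\qquad1+E_k\approx\|\nabla h\|_k^2.
\]

\begin{proposition}\label{PropEnergy}
For $k\geq3$,
\begin{equation}\label{energy}
\frac12\frac{dE_k}{dt}=\int_Q\frac{F'(s)}{1+h_x^2}\,|\partial_x^{k+1}h|^2\,dx\,ds+O(1+E_k).
\end{equation}
Consequently, $dE_k/dt\lesssim1+E_k$.
\end{proposition}

\begin{proof}
Let $g=\partial_x^kh$ and $\Phi=\partial_x^k\Psi$. Both vanish at $s=0,1$, and $g_t=\Phi_x$. By Lemma \ref{LemEll},
\[
\|\nabla g\|_{L^2}^2+\|\nabla\Phi\|_{L^2}^2\lesssim1+E_k,\qquad|A_t|+|A_x|\lesssim1.
\]
Integrating by parts in $x$,
\begin{equation}\label{e1}
\begin{split}
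\frac12\frac{dE_k}{dt}&=\frac12\int A_t\nabla g\cdot\nabla g-\int A_x\nabla g\cdot\nabla\Phi-\int A\nabla\Phi\cdot\nabla g_x\\
&=-\int A\nabla\Phi\cdot\nabla g_x+O(1+E_k).
\end{split}
\end{equation}

Next we differentiate \eqref{ell} $k$ times in $x$. The result is
\begin{equation}\label{e2}
\dv\big(A\nabla\Phi+M\nabla g+R\big)=F'g_x.
\end{equation}
Here $M$ is the Jacobian matrix of $A(\nabla h)\nabla\Psi$ with respect to $\nabla h=(h_x,J)$. The remainder $R$ collects the terms with at least two differentiated factors. Applying \eqref{moser3} to $w=(\nabla h,\nabla\Psi)$ gives
\begin{equation}\label{e3}
\|R_x\|_{L^2}\lesssim\|\nabla h\|_k.
\end{equation}
Using \eqref{defA} and then \eqref{kin}, we compute
\begin{equation}\label{M}
M=\begin{pmatrix}-\Psi_s&\Psi_x\\[1mm]-\Psi_x+2h_x\Psi_s/J&-(1+h_x^2)\Psi_s/J^2\end{pmatrix}
=U_1A+U_2\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}

Testing \eqref{e2} with $g_x$, we obtain
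\begin{equation}\label{e4}
\begin{split}
-\int A\nabla\Phi\cdot\nabla g_x={}&\int F'g_x^2+\int U_2\,(g_sg_{xx}-g_xg_{xs})\\
&+\int U_1A\nabla g\cdot\nabla g_x+\int R\cdot\nabla g_x.
\end{split}
\end{equation}
Since $A$ is symmetric, the second line equals
\[
-\frac12\int(U_1A)_x\nabla g\cdot\nabla g-\int R_x\cdot\nabla g,
\]
which is $O(1+E_k)$ by Lemma \ref{LemEll}(i) and \eqref{e3}. In the term containing $U_2$, we integrate by parts first in $x$ and then in $s$:
\begin{align*}
\int U_2\,(g_sg_{xx}-g_xg_{xs})&=-\int U_{2,x}\,g_sg_x-2\int U_2\,g_xg_{xs}\\
&=-\int U_{2,x}\,g_sg_x+\int U_{2,s}\,g_x^2.
\end{align*}
There are no boundary terms, because $g_x=0$ at $s=0,1$. Thus the right-hand side of \eqref{e4} is $\int(F'+U_{2,s})g_x^2+O(1+E_k)$. By \eqref{Us},
\[
F'+U_{2,s}=\frac{F'}{1+h_x^2}+O(1).
\]
Together with \eqref{e1}, this proves \eqref{energy}. The last assertion follows from $F'\leq L$ and $\|g_x\|_{L^2}^2\lesssim E_k$.
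\end{proof}

It remains to control $\cL(h)$. For each fixed $s$, the last equation in \eqref{kin} is a continuity equation on $\T$. The usual energy estimate and the method of characteristics give, for $m\geq2$,
\begin{equation}\label{Jest}
\begin{split}
|J(t)|_m&\leq|J(0)|_m\exp\Big(C_m\int_0^t|U|_{m+1}\,dt'\Big),\\
\|1/J(t)\|_{L^\infty}&\leq\|1/J(0)\|_{L^\infty}\exp\Big(\int_0^t\|U_x\|_{L^\infty}\,dt'\Big),
\end{split}
\end{equation}
where $C_m$ depends only on $m$. In addition, $\partial_th_x=\partial_xW_1$, so
\begin{equation}\label{hxest}
|h_x(t)|_3\leq|h_x(0)|_3+\int_0^t|W|_4\,dt'.
\end{equation}

\subsection{Proof of Theorem \ref{ThmExist}}

\textbf{Smooth data.} Assume first that $F$ and $h_0$ are smooth. By Lemma \ref{LemEll}(ii), the quantities $|U|_4$ and $|W|_4$ are bounded in terms of $\cL+E_5$. Combine \eqref{Jest} with $m=3$, \eqref{hxest}, and Proposition \ref{PropEnergy} with $k=5$. A continuity argument then gives $T>0$ and $C$, depending only on the quantities listed in the theorem, such that
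\begin{equation}\label{unif}
\cN(h(t))\leq C.
\end{equation}
This holds for $t\leq T$, as long as the smooth solution exists and $\partial_ys>0$.

While \eqref{unif} holds, $\partial_ys=1/J$ is bounded below. Also $\nabla\rho$ and $\nabla u$ are bounded, by a constant that may depend on $\|F'\|_{L^\infty}$ (cf.\ Lemma \ref{LemEll}(iii)). By Appendix \ref{AppSmooth}, the solution therefore exists on all of $[0,T]$. Proposition \ref{PropEnergy} shows, in addition, that $\sup_{t\leq T}\|\nabla h(t)\|_k$ is bounded in terms of $\|\nabla h_0\|_k$ and the same quantities, for every $k$.

\medskip
\textbf{Passage to the limit.} We record this step as a lemma, since it is needed again below.

\begin{lemma}\label{LemLimit}
Let $\rho_n$ be smooth solutions on $[0,T]$, with profiles $F_n$ and level curves $h_n$. Assume that $\|F_n\|_{L^\infty}$, $\sup F_n'$ and $\sup_t\cL(h_n(t))$ are bounded from above. Assume also that $F_n\to F$ a.e.\ and that $h_n(0)\to h_0$ uniformly.

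Then $h_n\to h$ uniformly, and $(\rho_n,u_n)\to(\rho,u)$ in $C([0,T];L^2)$. The limit is the unique stable solution whose datum is given by $(F,h_0)$. It has the form \eqref{level}, and it satisfies $D^2p\geq-C$ and $u\in L^\infty([0,T];L^\infty\cap BV)$. If $t_n\to t$, then $W_n(t_n)\to W(t)$ in $L^2(Q)$.
\end{lemma}

\begin{proof}
By \eqref{kin} and Lemma \ref{LemEll}(i), the functions $h_n$ are uniformly Lipschitz in $(t,x,s)$. So are their inverses $s_n$. Along a subsequence, both converge uniformly. The bounds on $F_n$ and $F_n'$ imply that $F_n$ is bounded in $BV$, and so $F\in BV$. Hence, uniformly in time,
\[
\|F_n(s_n)-F(s)\|_{L^1}\leq C\|F_n-F\|_{L^1}+C\|F\|_{BV}\|s_n-s\|_{L^\infty}\to0.
\]
Thus $\rho_n\to\rho:=F(s)$ in $C([0,T];L^2)$. The velocities and pressure gradients converge in the same space, and $\rho$ is a weak solution.

The bounds on $u$ and $D^2p$ follow from Lemma \ref{LemEll}. In particular, \eqref{onesided} holds with a linear $\mu$. By Appendix \ref{AppBV}, the solution is Lagrangian, and hence stable.

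Suppose that another solution with the same datum is $\tilde\mu$-stable. Then both solutions are $(\mu+\tilde\mu)$-stable; the sum satisfies \eqref{osgood} because $\mu\leq C\tilde\mu$ on $[0,1]$, by concavity. Theorem \ref{ThmUniq} shows that they coincide. The function $s$ is transported by $u$, so it too is uniquely determined, by Appendix \ref{AppBV}. Therefore the whole sequence converges.

Finally, $\partial_xh_n$ converges uniformly, by interpolation. Also $U_n(t_n)\to U(t)$ in $L^2$, because the changes of variables are uniformly bi-Lipschitz and converge uniformly. This gives the last assertion.
\end{proof}

\textbf{General data.} Since $F(s)-Ls$ is monotone, $F$ has limits at $0$ and $1$. Extend $F$ by these constants and mollify. Extend $h_0(x,s)-s$ by odd reflection across $s=0$ and $s=1$, and mollify in $(x,s)$ with an even kernel. These operations preserve the boundary values of $h_0$, the inequality $F'\leq L$, and the bounds for $\|F\|_{L^\infty}$, $\cN(h_0)$ and $\|\nabla h_0\|_k$.

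The resulting smooth solutions exist on a common interval $[0,T]$ and satisfy \eqref{unif}. Lemma \ref{LemLimit} and weak lower semicontinuity complete the proof. \qed

\subsection{Proof of Theorem \ref{ThmMuskat}}

We shall apply Theorem \ref{ThmExist} on successive time intervals. The obstacle is that $\cN$ may grow inside the thin layer, which would shorten the intervals. The next lemma shows that only the limiting level curves matter.

Call a family of level curves $h$ \emph{uniformly regular} if $\|1/J\|_{L^\infty}$ and each of the norms $|\nabla h|_k$, $k\geq0$, are bounded on the family.

\begin{lemma}\label{LemPersist}
Let $F_n$ be smooth, nonincreasing and uniformly bounded, with $F_n\to F$ a.e. Let $h_{0,n}$ be smooth and uniformly regular, with $h_{0,n}\to h_0$ uniformly. Let $T_0$ be the time given by Theorem \ref{ThmExist} for $(F,h_0)$.

Then, for large $n$, the smooth solutions with data $(F_n,h_{0,n})$ exist on $[0,T_0]$. Their level curves $h_n(t)$, $t\leq T_0$, are uniformly regular.
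\end{lemma}

\begin{proof}
All the norms $\|\nabla h_0\|_k$ are finite. By the proof of Theorem \ref{ThmExist} and Lemma \ref{LemEll}(ii), the solution with data $(F,h_0)$ satisfies
\[
B:=\sup_{t\leq T_0}|W(t)|_5<\infty.
\]

Consider a time interval $[0,t_n)\subset[0,T_0]$ on which $|W_n|_5\leq B+1$. By \eqref{UW}, $|U_n|_5$ is bounded there, independently of $n$. By \eqref{Jest}, so are $|J_n|_4$ and $\|1/J_n\|_{L^\infty}$. Since $\partial_xh_n=\int_0^s\partial_xJ_n\,ds'$, it follows that $\cL(h_n)$ is bounded.

Proposition \ref{PropEnergy}, Lemma \ref{LemEll}(ii) and \eqref{Jest} now show that the $h_n(t)$, $t<t_n$, are uniformly regular. By the smooth case of Theorem \ref{ThmExist}, the solutions extend, with uniformly regular level curves, to $[0,t_n+\varepsilon]$, where $\varepsilon>0$ is independent of $n$.

Suppose that the lemma is false. Then, for infinitely many $n$, there is a first time $t_n\leq T_0$ at which $|W_n(t_n)|_5\geq B+1$. Pass to a subsequence with $t_n\to t_*$, and apply Lemma \ref{LemLimit} on $[0,\min\{T_0,t_*+\varepsilon/2\}]$. We get $W_n(t_n)\to W(t_*)$ in $L^2$.

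By Lemma \ref{LemEll}(ii), the sequence $W_n(t_n)$ is bounded in $H^1_sH^6_x$. This space embeds compactly in $L^\infty_sH^5_x$. Hence
\[
|W_n(t_n)|_5\to|W(t_*)|_5\leq B,
\]
which is a contradiction.
\end{proof}

We now prove the theorem. Let $F=\rho_-$ on $(0,\frac12)$ and $F=\rho_+$ on $(\frac12,1)$. Let $h^*(t)$ be affine in $s$ on each of these two intervals, with values $0$, $\eta(t)$ and $1$ at $s=0$, $\frac12$ and $1$. Then $\rho(t)$ is given by $(F,h^*(t))$, and the family $h^*(t)$, $t\leq T$, is uniformly regular. This has two consequences.

First, Theorem \ref{ThmExist} provides a lifespan $T_0$ for the data $(F,h^*(t))$ that is independent of $t$.

Second, $\rho$ is a stable solution. Indeed, Lemma \ref{LemEll}, applied at each fixed time to mollifications of $(F,h^*(t))$, shows that $D^2p\geq-C$ and that $u\in L^\infty([0,T];L^\infty\cap BV)$. Appendix \ref{AppBV} then shows that $\rho$ is Lagrangian.

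Set $F_\delta(s):=f((s-\frac12)/\delta)$, $I_\delta:=[\frac12-2\delta,\frac12+2\delta]$ and $t_j:=jT_0$. We argue by induction on $j$, with the following hypothesis at time $t_j<T$:
\begin{enumerate}
\item[(a)] For small $\delta$, there are smooth curves $y=h^\delta(x,s)$, $s\in I_\delta$, on which $\rho^\delta(t_j)=F_\delta(s)$. Above and below them, $\rho^\delta(t_j)=\rho_\pm$.
\item[(b)] The function $1/\partial_sh^\delta$ is positive and bounded, and $h^\delta$, $\partial_sh^\delta$ are bounded in every $H^k_x$, uniformly in $s\in I_\delta$ and in $\delta$.
\item[(c)] $h^\delta(\cdot,\frac12)\to\eta(t_j)$ uniformly as $\delta\to0$.
\end{enumerate}
At $t_0=0$ this holds with $h^\delta=\eta(0,x)+s-\frac12$.

Outside the transition layer the density is constant, so we are free to choose new level curves there. Let $\chi_\delta(s)\in[0,1]$ be a smooth cutoff, supported in the interior of $I_\delta$ and equal to $1$ for $|s-\frac12|\leq\delta$. For $\pm(s-\frac12)\geq0$, define
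\[
\tilde J^\delta:=\chi_\delta\,\partial_sh^\delta+(1-\chi_\delta)\,c^\delta_\pm(x),\qquad
\tilde h^\delta(x,s):=h^\delta(x,\tfrac12)+\int_{1/2}^s\tilde J^\delta(x,s')\,ds'.
\]
The functions $c^\delta_\pm$ are determined by the conditions $\tilde h^\delta(x,0)=0$ and $\tilde h^\delta(x,1)=1$. By (b) and (c), they are bounded in every $H^k$, and
\[
c_-^\delta\to2\eta(t_j),\qquad c_+^\delta\to2(1-\eta(t_j))\qquad\text{uniformly}.
\]
Consequently, for small $\delta$, the $\tilde h^\delta$ are smooth and uniformly regular, and they converge uniformly to $h^*(t_j)$. They agree with $h^\delta$ for $|s-\frac12|\leq\delta$. So $\rho^\delta(t_j)$ is given by $(F_\delta,\tilde h^\delta)$.

Apply Lemma \ref{LemPersist} along an arbitrary sequence $\delta\to0$. It follows that, for small $\delta$, the solution $\rho^\delta$ extends to $[t_j,t_{j+1}]$ with uniformly regular level curves. By Lemma \ref{LemLimit}, it converges to the stable solution with datum $\rho(t_j)$. On $[t_j,t_{j+1}]\cap[0,T]$, that solution is $\rho$, so the level curve $s=\frac12$ converges uniformly to $\eta$. Hence (a)--(c) hold at $t_{j+1}$, if $t_{j+1}<T$.

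After finitely many steps we reach the time $T$. Let $\eta^\delta$ be the level curve $s=\frac12$. It converges uniformly to $\eta$ and is bounded in every $H^k$, so it converges in every $H^k$. Finally, the uniform bounds on $\nabla h$ and $1/J$ show that the transition layer has width $O(\delta)$, and that $|\nabla\rho^\delta|\leq C\|F_\delta'\|_{L^\infty}\leq C/\delta$. \qed

\appendix
\section{Background results}\label{App}

\subsection{Calculus inequalities}\label{AppCalc}

We use three standard consequences of the Gagliardo--Nirenberg inequalities on $\T$ (cf.\ \cite[Chapter 13]{Tay}). Let $G$ be smooth near a compact set that contains the range of $w$, and let $m\geq1$. Then
\begin{gather}
\|G(w)\|_{H^m}\leq C(1+\|w\|_{H^m}),\label{moser1}\\
\|[\partial_x^m,a]w\|_{L^2}\leq C\big(\|a_x\|_{L^\infty}\|w\|_{H^{m-1}}+\|a\|_{H^m}\|w\|_{L^\infty}\big).\label{moser2}
\end{gather}
Moreover, if $l\geq2$, $j_1,\dots,j_l\geq1$ and $j_1+\dots+j_l\leq m+1$, then
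\begin{equation}\label{moser3}
\|\partial_x^{j_1}w\cdots\partial_x^{j_l}w\|_{L^2}\leq C\|w_x\|_{L^\infty}^{l-1}\|w\|_{H^m}.
\end{equation}

\subsection{Smooth solutions of IPM}\label{AppSmooth}

For $\rho_0\in C^\infty(\overline\Omega)$, the system \eqref{ipm} has a unique local smooth solution. It can be continued as long as $\|\nabla u\|_{L^\infty}+\|\nabla\rho\|_{L^\infty}$ remains bounded.

Indeed, $u=-\mathbb P(\rho e_2)$, where the Leray projector $\mathbb P$ is bounded on every $H^m(\Omega)$, and $u$ is tangent to the boundary. Therefore
\[
\frac d{dt}\|\rho\|_{H^m}\leq C_m\big(\|\nabla u\|_{L^\infty}+\|\nabla\rho\|_{L^\infty}\big)\|\rho\|_{H^m},\qquad m\geq3.
\]
The usual iteration scheme is then bounded in $H^m$ and contracts in $L^2$, as for the Euler equations in a bounded domain \cite{Tem}.

\subsection{Transport by $BV$ vector fields}\label{AppBV}

Let $u$ be a bounded, divergence-free vector field on a flat torus, with $u\in L^1([0,T];BV)$. By Ambrosio's theorem \cite{Amb}, $u$ has a unique measure preserving flow. Bounded solutions of the transport equation are determined by their initial data and are constant along this flow.

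The same holds in $\Omega$ if $u_2=0$ on $\partial\Omega$. To see this, extend $u_1$ evenly and $u_2$ oddly across the walls. The function $1_\Omega$ is then a stationary solution, so the flow leaves $\Omega$ invariant.

\end{document}
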